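\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Prob}{Problem}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem*{note}{Note}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[Values of the Lobachevsky Function]{Linear Independence of Values of the\\
Lobachevsky Function at Rational Angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost all $N$ the values of the Lobachevsky function at the
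multiples of $\pi/N$ span a rational vector space of dimension at least
$N^{2/3}(\log N)^{-1/3-\varepsilon}$. Milnor conjectured that the dimension is
$\varphi(N)/2$. The same lower bound holds for polylogarithms of any fixed weight
$k\ge2$ at the $N$th roots of unity.
\end{abstract}
\maketitle

\section{Introduction}

In the course of computing hyperbolic volumes, J. Milnor \cite{M1,M2} was led to
ask for all rational linear relations among the values of the {\it Lobachevsky
function\/}
\[
\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt
=\frac12\sum_{j=1}^\infty\frac{\sin 2j\theta}{j^2}
\]
at rational multiples of $\pi$. This function enters geometry because an ideal
tetrahedron with dihedral angles $\alpha,\beta,\gamma$ has volume
$\Lambda(\alpha)+\Lambda(\beta)+\Lambda(\gamma)$. It is odd, has period $\pi$, and
satisfies the Kubert identities
$\Lambda(q\theta)=q\sum_{j=0}^{q-1}\Lambda(\theta+\pi j/q)$. Milnor conjectured
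that these properties account for every relation.

Let $m(N)$ be the dimension of the vector space over $\Q$ spanned by the numbers
$\Lambda(\pi a/N)$ with $a\in\Z$. We call $N$ the {\it level}. The known relations
give $m(N)\le\varphi(N)/2$ for $N\ge3$, and the conjecture takes the following
form.

\begin{Prob}[Milnor's conjecture]\label{Milnor}
Prove that $m(N)=\varphi(N)/2$ for every $N\ge3$.
\end{Prob}

We know of no published proof that $m(N)\ge2$ for even one level. We do not solve
Problem \ref{Milnor} in full. We prove that, for each $\varepsilon>0$,
\[
m(N)>\frac{N^{2/3}}{(\log N)^{1/3+\varepsilon}}
\]
for all $N$ outside a set of density zero. More precisely, if $\delta\ge\sqrt P$,
then only $O(\delta^3P^{-1}\log P)$ levels with $P/2<\varphi(N)\le P$ have
$m(N)\le\delta$. The proof treats all of these levels together, in four steps:

\begin{enumerate}
\item Combine dilates of the Hurwitz zeta function so that the result takes
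algebraic values at every positive rational point whose denominator is one of
the levels.
\item Bound the Gram determinant of the lattice of such combinations, and deduce
that its short vectors span a subspace of small codimension.
\item Show that a short combination with many zeros at these points must have
many more.
\item Use a Casorati determinant to show that the extra zeros impose too many
independent conditions.
\end{enumerate}

The closest earlier work concerns the Chowla--Milnor conjecture, in which
$\Lambda(\pi a/N)$ is replaced by the Hurwitz zeta value $\zeta(k,a/N)$. For the
span of the odd parts of these values, Lai and Li \cite{LL} found a lower bound of
order $\log N$, and Li \cite{L} raised it to order $\sqrt{N/\log N}$. (An appendix
to \cite{L} derives the Chowla--Milnor conjecture from an external statement about
Dirichlet $L$-values, which we have not examined and do not use.) These bounds do
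not carry over to $m(N)$, because the Fourier transform that connects the two
families has coefficients in a cyclotomic field. For instance, the numbers
$\zeta(2,a/N)+\zeta(2,1-a/N)$ span a space of dimension $\varphi(N)/2$, although
their Fourier transforms are all rational multiples of $\pi^2$. The irrationality
of $4\Lambda(\pi/3)/\sqrt3$ and of $2\Lambda(\pi/4)$ is the subject of \cite{CDT}
and \cite{O}, but it does not give the irrationality of a ratio of two values of
$\Lambda$.

Several of our tools come from work on odd zeta values. Dilates were used to
eliminate unwanted values by Fischler, Sprang, and Zudilin \cite{FSZ} and by Lai
and Yu \cite{LY}; see also \cite{FLSZ}. Fischler \cite{F} introduced Siegel's lemma
into the subject, along with a way of removing the denominators of harmonic sums,
which appears in \cite{L} in a form close to ours. The strongest bounds in these
papers have exponent $1/2$. We reach $2/3$ by using all the successive minima of a
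lattice in place of one short vector. Step 3 is the classical extrapolation of
Gel'fond and Schneider \cite{W}, and step 4 is a difference analogue of
Shidlovskii's lemma in the form given by Bertrand and Beukers \cite{BB}.

\section{From Polylogarithms to Algebraic Numbers}

We fix an integer $k\ge2$ and write
\[
\Li_k(z)=\sum_{j\ge1}\frac{z^j}{j^k},\qquad
\zeta(k,x)=\sum_{j\ge0}\frac1{(x+j)^k},\qquad \ee(x)=e^{2\pi ix}.
\]
The $N$th cyclotomic polynomial is $\Phi_N$. Denominators of rational numbers are
always taken in lowest terms.

\begin{Def}
Let $d_k(N)$ be the dimension over $\Q$ of the span of the complex numbers
$\Li_k(\omega)$ with $\omega^N=1$.
\end{Def}

This span is stable under complex conjugation. Since
$\Li_2(e^{2i\theta})=\pi^2/6-\theta(\pi-\theta)+2i\Lambda(\theta)$ for
$0\le\theta\le\pi$, we have
\begin{equation}\label{Eq:dm}
d_2(N)=m(N)+1.
\end{equation}

\begin{Lem}\label{Lem:U}
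There are numbers $\theta_{N,i}\in\C$ and polynomials $U_{N,i}\in\Z[z]$, for
$1\le i\le d_k(N)$, such that
\[
\zeta(k,a/N)=\sum_i\theta_{N,i}\,U_{N,i}\bigl(\ee(a/N)\bigr)
\qquad(1\le a\le N).
\]
\end{Lem}
\begin{proof}
Choose a basis $\theta_{N,i}$ of the span, scaled so that
$\Li_k(\ee(b/N))=\sum_ic_{b,i}\theta_{N,i}$ with integers $c_{b,i}$. By
orthogonality of characters,
\[
\zeta(k,a/N)=N^{k-1}\sum_{b=1}^N\ee(-ab/N)\Li_k\bigl(\ee(b/N)\bigr).
\]
So we may take $U_{N,i}(z)=N^{k-1}\sum_{b=1}^Nc_{b,i}z^{N-b}$.
\end{proof}

For a positive integer $D$ and a real number $x>0$, let
\[
H_D(x)=\sum_{1\le j<Dx}\frac1{(Dx-j)^k}.
\]
If $y$ is the number in $(0,1]$ congruent to $Dx$ modulo $1$, then
\begin{equation}\label{Eq:H}
\zeta(k,Dx)=\zeta(k,y)-H_D(x).
\end{equation}

Next we choose our parameters. Let $P\ge2$ be real, let $\delta\ge\sqrt P$ be an
integer, and put
\[
\cN=\{N: P/2<\varphi(N)\le P,\ d_k(N)\le\delta\},\qquad
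\nu=\sum_{N\in\cN}\varphi(N),\qquad \sigma=\sum_{N\in\cN}\varphi(N)^2.
\]
Thus $P\nu/2\le\sigma\le P\nu$. Since $\varphi(N)\ge\sqrt{N/2}$, every $N\in\cN$ is
at most $2P^2$. Our aim is to bound $\nu$. Set
\[
X=10^5\delta,\qquad \lambda=4000kX,\qquad E=\lfloor\nu/250\rfloor.
\]
All the remaining lemmas and propositions are proved under the assumptions
\begin{equation}\label{Eq:assume}
\nu\ge600P,\qquad \lambda\le P;
\end{equation}
the other cases will be trivial. These assumptions imply that $E\ge\nu/300\ge2P$,
that $P\ge64$, and that $N>X$ for every $N\in\cN$.

Finally, let $n$ be an integer that is sufficiently large in terms of everything
chosen so far, including the polynomials $U_{N,i}$, and set
\[
R=40n,\qquad L=\lambda n=100kXR.
\]
In estimates involving $n$, implied constants may depend on all of these earlier
choices, but not on $n$. For $1\le D\le X$ and $0\le l<L-kDR$, define
\[
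\Pi_D(x)=\binom{Dx-1}{DR},\qquad b_{D,l}(x)=\Pi_D(x)^k\binom xl.
\]
The zeros of $\Pi_D$ are simple, and they are the points $t\in(0,R]$ with
$Dt\in\Z$. For each $D$, the $b_{D,l}$ form a basis for the multiples of $\Pi_D^k$
of degree less than $L$.

\begin{Def}
Let $A=(A_1,\dots,A_X)$, where
\[
A_D(x,z)=\sum_{0\le l<L-kDR}\ \sum_{0\le j<E}a_{D,l,j}\,b_{D,l}(x)z^j
\]
with complex {\it coordinates\/} $a_{D,l,j}$. We say that $A$ is {\it admissible\/}
if
\begin{equation}\label{Eq:adm}
\sum_{D=1}^XA_D(x,z)\,U_{N,i}(z^D)\equiv0\pmod{\Phi_N(z)}
\end{equation}
for all $N\in\cN$ and all $i$. The admissible $A$ form a complex vector space
$\cA$. We put
\[
F_A(x)=\sum_{D=1}^XA_D\bigl(x,\ee(x)\bigr)\zeta(k,Dx),\qquad
G_A(x,z)=\sum_{D=1}^XA_D(x,z)H_D(x).
\]
\end{Def}

The number $u$ of coordinates satisfies $0.99XEL\le u\le XEL$. It is enough to
impose \eqref{Eq:adm} at $x=0,1,\dots,L-1$, so $\cA$ is defined by at most
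$\delta\nu L$ linear equations with integer coefficients.

\begin{Prop}\label{Prop:FG}
If $A$ is admissible and $x$ is a positive rational number with denominator in
$\cN$, then $F_A(x)=-G_A(x,\ee(x))$.
\end{Prop}
\begin{proof}
Let $N$ be the denominator, so that $\omega=\ee(x)$ is a root of $\Phi_N$. By
\eqref{Eq:H} and Lemma \ref{Lem:U},
\[
\zeta(k,Dx)=\sum_i\theta_{N,i}U_{N,i}(\omega^D)-H_D(x).
\]
We multiply by $A_D(x,\omega)$ and sum on $D$. The coefficient of each
$\theta_{N,i}$ vanishes by \eqref{Eq:adm}.
\end{proof}

The factors $\Pi_D^k$ keep the denominators of these algebraic numbers small. Let
\[
\Delta_N=N^{2L}\lcm(1,2,\dots,XR)^k.
\]

\begin{Lem}\label{Lem:size}
Let $N\in\cN$.
\begin{enumerate}
\item If $0<x\le R$ and $Nx\in\Z$, then $\Delta_Nb_{D,l}(x)H_D(x)$ is an integer,
and $0\le H_D(x)\le2N^k$.
\item If $x\in\C$ and $|x|\le L$, then $\Delta_N|b_{D,l}(x)|\le P^{6L}$.
\end{enumerate}
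\end{Lem}
\begin{proof}
If $Ny\in\Z$ then $N^{2j}\binom yj\in\Z$. Indeed, $\binom yj$ is a $p$-adic integer
for $p\nmid N$, while for $p\mid N$ its valuation is at least
$-jv_p(N)-v_p(j!)\ge-2jv_p(N)$. Now for $1\le j\le DR$ we have
\[
\frac{\Pi_D(x)}{Dx-j}=\binom{Dx-1}{j-1}\binom{Dx-j-1}{DR-j}
\int_0^1t^{j-1}(1-t)^{DR-j}\,dt,
\]
and the denominator of the integral divides $\lcm(1,\dots,DR)$. We raise this
identity to the $k$th power and multiply by $\binom xl$. Since $kDR+l<L$, it follows
that $\Delta_Nb_{D,l}(x)(Dx-j)^{-k}$ is an integer for $1\le j<Dx$. The numbers
$Dx-j$ that occur in $H_D(x)$ are distinct positive multiples of $1/N$, so
$H_D(x)\le N^k\zeta(k)$. This proves (1).

For $|x|\le L$ we have $\bigl|\binom xl\bigr|\le\binom{L+l-1}{l}\le4^L$ and
\[
|\Pi_D(x)|\le\frac{(2DL)^{DR}}{(DR)!}\le\Bigl(\frac{2eL}R\Bigr)^{DR}\le P^{DR}.
\]
Hence $|b_{D,l}(x)|\le(4P)^L$. Since $\lcm(1,\dots,j)\le3^j$ by \cite{H}, we also
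have $\Delta_N\le(16P^4)^L$. Now (2) follows from $P\ge64$.
\end{proof}

\section{From Linear Equations to Determinants}

Siegel's lemma supplies one small solution of a system of linear equations. We
need small solutions in almost every direction. As in Bombieri and Vaaler
\cite{BV}, they come from a Gram determinant.

\begin{Lem}\label{Lem:Gram}
Let $\Gamma\subseteq\Z^u$ be the lattice of solutions of at most $q$ homogeneous
linear equations whose coefficients are integers of absolute value at most $e^h$,
where $h\ge0$. Let $Y>0$, and suppose that the vectors of $\Gamma$ of Euclidean
length at most $e^Y$ span a subspace of codimension $c$ in $\Gamma\otimes\Q$. Then
\[
cY\le qh+\tfrac12u\log u.
\]
\end{Lem}
\begin{proof}
Let $B$ be the matrix of a maximal independent set of the equations, and let
$r\le q$ be its number of rows. The lattice $\Gamma$ has the same covolume as the
lattice of integer vectors orthogonal to it \cite[Chapter I]{S}. The rows of $B$
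generate a sublattice of finite index in the latter. Thus, by Hadamard's
inequality,
\[
\operatorname{covol}(\Gamma)^2\le\det(BB^t)\le(ue^{2h})^r.
\]
The unit ball of dimension $u-r$ contains a cube of side $2/\sqrt u$. So
Minkowski's second theorem shows that the product of the successive minima of
$\Gamma$ is at most
$u^{(u-r)/2}\operatorname{covol}(\Gamma)\le u^{u/2}e^{qh}$. All the minima are at
least $1$, and $c$ of them exceed $e^Y$.
\end{proof}

\begin{Def}
Let $I$ and $J$ be the sets of rational numbers with denominator in $\cN$ that lie
in $(20n,21n]$ and in $(20n,26n]$, respectively. Let $\cA_I$ be the space of all
$A\in\cA$ such that
\begin{equation}\label{Eq:zero}
G_A(x,z)\equiv0\pmod{\Phi_N(z)}
\end{equation}
for every $x\in I$, where $N$ is the denominator of $x$. Define $\cA_J$ in the same
way, with $J$ in place of $I$. Let $\Gamma$ be the lattice of elements of $\cA_I$
with integer coordinates.
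\end{Def}

The set $I$ has $\nu n$ points, of which $\varphi(N)n$ have denominator $N$. Each of
these contributes $\varphi(N)$ linear equations, so
\begin{equation}\label{Eq:codimI}
\dim\cA-\dim\cA_I\le\sigma n.
\end{equation}
From now on we take
\[
h=7L\log P,\qquad Y=\frac{\nu n}{4P},
\]
and we call an element of $\Gamma$ {\it short\/} if its coordinate vector has length
at most $e^Y$.

\begin{Prop}\label{Prop:short}
The short elements of $\Gamma$ span a subspace of $\cA_I$ whose codimension $c$
satisfies
\[
cY\le(\delta\nu L+\sigma n)h+O(n\log n).
\]
\end{Prop}
\begin{proof}
We write \eqref{Eq:adm} at $x=0,\dots,L-1$, and \eqref{Eq:zero} multiplied by
$\Delta_N$, as the vanishing of the coefficients of remainders modulo $\Phi_N$. This
gives at most $\delta\nu L+\sigma n$ equations. The remainders of $z^j$ and of
$z^jU_{N,i}(z^D)$ have integer coefficients that do not depend on $n$. By Lemma
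\ref{Lem:size}, our equations therefore have integer coefficients of size
$O(P^{6L})$, which is at most $e^h$ for large $n$. In particular $\Gamma$ spans
$\cA_I$. Since $u=O(n)$, the result follows from Lemma \ref{Lem:Gram}.
\end{proof}

\section{Zeros of Short Solutions}

We now show that a short element of $\Gamma$ satisfies many equations that we did
not impose.

\begin{Prop}\label{Prop:extra}
If $h<Y$, then every short element of $\Gamma$ lies in $\cA_J$.
\end{Prop}
\begin{proof}
Let $A$ be short, let $x\in J$ have denominator $N$, and put
$\alpha=\Delta_NG_A(x,\ee(x))$. By Lemma \ref{Lem:size}, the polynomial
$\Delta_NG_A(x,z)$ lies in $\Z[z]$. So $\alpha$ is an algebraic integer in the $N$th
cyclotomic field, and each of its conjugates has absolute value at most
\[
2N^kuP^{6L}e^Y\le e^{Y+h}.
\]

For $\alpha$ itself we can do much better. The function $F_A(w)$ is holomorphic on
the closed disk $|w-20n|\le19n$. On this disk we have $|w|\le L$ and
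$|\zeta(k,Dw)|\le2$, and for $0\le j<E$ we have
\[
|\ee(w)^j|\le e^{38\pi En}\le e^{\nu n/2}.
\]
Hence $\Delta_N|F_A(w)|\le2uP^{6L}e^{Y+\nu n/2}\le e^{Y+h+\nu n/2}$ there. By
Proposition \ref{Prop:FG}, $F_A$ vanishes at the $\nu n$ points of $I$. Each of them
is within $6n$ of $x$ and at least $18n$ away from the boundary of the disk.
Applying the maximum principle to $F_A(w)/\prod_{y\in I}(w-y)$, we get
\[
|\alpha|=\Delta_N|F_A(x)|\le3^{-\nu n}e^{Y+h+\nu n/2}\le e^{Y+h-\nu n/2}.
\]

Since $\varphi(N)\le P$, the norm of $\alpha$ has absolute value at most
$e^{P(Y+h)-\nu n/2}$. This is less than $1$ because $h<Y$. Thus $\alpha=0$, and
since $\Phi_N$ is irreducible over $\Q$, it divides $G_A(x,z)$.
\end{proof}

\section{Counting the Exceptional Levels}

To compare Propositions \ref{Prop:short} and \ref{Prop:extra}, we must know that a
fixed proportion of the $6\sigma n$ equations defining $\cA_J$ are independent on
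$\cA$. The proof of this fact is postponed to Section \ref{Sec:rank}.

\begin{Prop}\label{Prop:rank}
We have $\dim\cA-\dim\cA_J\ge2\sigma n$.
\end{Prop}

\begin{Thm}\label{Thm:main}
For each $k\ge2$ there is a constant $C_k$ with the following property. If $P\ge2$
and $\delta\ge\sqrt P$, then the number of $N$ with $P/2<\varphi(N)\le P$ and
$d_k(N)\le\delta$ is at most
\[
C_k\frac{\delta^3\log P}{P}.
\]
\end{Thm}
\begin{proof}
We may assume that $\delta$ is an integer, so that we are counting the elements of
$\cN$. Note that $|\cN|\le2\nu/P$ and $\lambda=4\cdot10^8k\delta$. If $\nu<600P$ then
$|\cN|<1200$, and if $\lambda>P$ then $|\cN|\le2P^2\le2\lambda^3/P$. The theorem
holds in both cases. So we may assume \eqref{Eq:assume}, and it suffices to show
that
\begin{equation}\label{Eq:nu}
\nu\le112\,\delta\lambda^2\log P.
\end{equation}

If $h\ge Y$, then $\nu\le28P\lambda\log P$, and \eqref{Eq:nu} follows from
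$P\le\delta^2\le\delta\lambda$. Suppose then that $h<Y$. By Proposition
\ref{Prop:extra}, the short elements of $\Gamma$ lie in $\cA_J$. By Proposition
\ref{Prop:rank} and \eqref{Eq:codimI}, the codimension of $\cA_J$ in $\cA_I$ is at
least $\sigma n$. Hence Proposition \ref{Prop:short} gives
\[
\frac{\nu^2n^2}8\le\sigma nY\le(\delta\nu L+\sigma n)h+O(n\log n)
\le7\nu\lambda(\delta\lambda+P)n^2\log P+O(n\log n).
\]
Dividing by $\nu n^2$ and letting $n\to\infty$, we obtain \eqref{Eq:nu}.
\end{proof}

\begin{note}
The dimension of $\cA$ is of order $\delta^2\nu n$, while $\cA_J$ is cut out by about
$P\nu n$ equations. So when $\delta$ is much larger than $\sqrt P$, there is nothing
contradictory about one nonzero solution vanishing on all of $J$. This is why we
need the span of all the short solutions.
\end{note}

We can now deduce the bound stated in the introduction.

\begin{Thm}\label{Thm:almost}
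Let $k\ge2$ and $\varepsilon>0$. Then
\[
d_k(N)>\frac{N^{2/3}}{(\log N)^{1/3+\varepsilon}}
\]
for all $N$ outside a set of density zero. The same holds for $m(N)$.
\end{Thm}
\begin{proof}
Let $T$ be large, and put $\delta=T^{2/3}(\log T)^{-1/3-\varepsilon}$ and
$P_0=T(\log T)^{-3\varepsilon/2}$. Apart from boundedly many exceptions, an integer
$N\le T$ that violates the inequality has $d_k(N)\le\delta$. The number of $N$ with
$\varphi(N)\le P_0$ is $O(P_0)$; see \cite{B}. For the others we apply Theorem
\ref{Thm:main} with $P=T,T/2,T/4,\dots$, as long as $P\ge P_0$. The total is
\[
O\bigl(P_0+\delta^3P_0^{-1}\log T\bigr)=O\bigl(T(\log T)^{-3\varepsilon/2}\bigr).
\]
The statement for $m(N)$ follows from \eqref{Eq:dm} and the statement for $d_2(N)$
with $\varepsilon/2$ in place of $\varepsilon$.
\end{proof}

With a smaller exponent, the exceptional set is much thinner.

\begin{Cor}
Let $1/2\le\vartheta<2/3$ and $\varepsilon>0$. The number of $N\le T$ with
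$m(N)\le N^\vartheta$ is $O(T^{3\vartheta-1+\varepsilon})$, and likewise for
$d_k(N)$. In particular, $m(p)>p^\vartheta$ for almost all primes $p$.
\end{Cor}
\begin{proof}
Since $N=O(\varphi(N)^{1+\varepsilon/3})$, each such $N$ with $P/2<\varphi(N)\le P$
is counted by Theorem \ref{Thm:main} with $\delta$ a constant multiple of
$P^{\vartheta(1+\varepsilon/3)}$. We sum over the powers $P$ of $2$ with
$2\le P\le2T$.
\end{proof}

\section{Proof of the Rank Estimate}\label{Sec:rank}

It remains to prove Proposition \ref{Prop:rank}. For $i\ge0$ we define the rational
function
\[
s_{D,i}(x)=\sum_{j=0}^{Di-1}\frac1{(Dx+j)^k},
\]
and we write $s_D$ for $s_{D,1}$. Then
\begin{equation}\label{Eq:shift}
H_D(x+i)=H_D(x)+s_{D,i}(x)\qquad(x>0).
\end{equation}
We begin with an independence statement of a type that goes back to H\"older. The
last step of its proof is also used in \cite[Lemma 4.2]{L}.

\begin{Lem}\label{Lem:indep}
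If $p_0,p_1,\dots,p_X$ are rational functions such that
$p_0(y)+\sum_{D=1}^Xp_D(y)H_D(y)=0$ for all large integers $y$, then they are all
zero.
\end{Lem}
\begin{proof}
Suppose not. Then one of $p_1,\dots,p_X$ is nonzero. We choose a nontrivial relation
in which as few of these as possible are nonzero, and divide so that one of them is
$1$. Subtracting the relation at $y$ from the relation at $y+1$ and using
\eqref{Eq:shift}, we get a shorter relation, which must be trivial. So
$p_1,\dots,p_X$ are periodic, hence constant, and
\[
\sum_{D=1}^Xp_Ds_D(y)=p_0(y)-p_0(y+1).
\]
Let $D$ be the largest index with $p_D\ne0$. On each side, add up the coefficients
of $(y-t)^{-k}$ in the partial fraction expansion over all $t\in-1/D+\Z$. The right
side gives $0$ and the left side gives $p_DD^{-k}$, a contradiction.
\end{proof}

Now let $A$ be a nonzero element of $\cA$. For each $x$ we regard $A(x)$ as an
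$X$-tuple $(A_1(x),\dots,A_X(x))$ of polynomials in $z$ of degree less than $E$. Let
$\cV$ be the complex span of all the tuples $A(x)$, and let $\cB\subseteq\C[z]$ be
the span of all their entries. Put
\[
\rho=\dim\cV,\qquad \beta=\dim\cB,\qquad w=\rho+\beta.
\]
Then $\beta\le E$ and $\rho\le X\beta$, so $w=O(1)$. We define vectors in
$(\cV\oplus\cB)\otimes\C(x)$ by
\[
v_i(x)=\Bigl(A(x+i),\ \sum_{D=1}^Xs_{D,i}(x)A_D(x+i)\Bigr)\qquad(i\ge0).
\]

\begin{Def}
The {\it Casorati determinant\/} of $A$ is the rational function
$W(x)=\det(v_0(x),\dots,v_{w-1}(x))$, computed in any basis of $\cV\oplus\cB$.
\end{Def}

\begin{Lem}\label{Lem:W}
The Casorati determinant is not identically zero. It has no positive poles, and at
most $(\rho+\beta)L+O(1)$ positive zeros, counted with multiplicity.
\end{Lem}
\begin{proof}
Consider the map
\[
\tau\bigl(T(x),B(x)\bigr)=\Bigl(T(x+1),\ B(x+1)+\sum_Ds_D(x)T_D(x+1)\Bigr)
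\]
on $(\cV\oplus\cB)\otimes\C(x)$. It is additive, satisfies
$\tau(fv)=f(x+1)\tau(v)$ for $f\in\C(x)$, and takes $v_i$ to $v_{i+1}$. So if some
$v_j$ is a linear combination of $v_0,\dots,v_{j-1}$ over $\C(x)$, then so is every
$v_i$. Thus if $W=0$, there is a nonzero linear form with polynomial coefficients
that annihilates all the $v_i$.

We specialize this form at a positive integer $x_0$ at which it does not vanish. We
obtain linear forms $f$ on $\cV$ and $g$ on $\cB$, not both zero, such that
\[
f\bigl(A(y)\bigr)+\sum_Dg\bigl(A_D(y)\bigr)\bigl(H_D(y)-H_D(x_0)\bigr)=0
\]
for all integers $y\ge x_0$. By Lemma \ref{Lem:indep}, the polynomials $g(A_D(y))$
are zero, and hence so is $f(A(y))$. By the definitions of $\cB$ and $\cV$ this means
that $g=0$ and $f=0$, a contradiction.

The functions $s_{D,i}$ with $i<w$ vanish at infinity, and they have a common
denominator $q(x)$ of degree $O(1)$ with no positive zeros. So $q^\beta W$ is a
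nonzero polynomial of degree at most $wL+O(1)$.
\end{proof}

We shall also need to know that a large space of polynomials has large image modulo
most of the $\Phi_N$.

\begin{Lem}\label{Lem:beta}
Let $\beta_N$ be the dimension of the image of $\cB$ in $\C[z]/(\Phi_N)$. If
$\beta\ge11E/12$, then $\sum_{N\in\cN}\varphi(N)\beta_N\ge\sigma/2$.
\end{Lem}
\begin{proof}
Since $\varphi(N)\le E/2$, we can divide $\cN$ into groups so that the sum of
$\varphi(N)$ over each group is at most $E$, and exceeds $E/2$ for all groups but at
most one. There are at most $2\nu/E+1\le3\nu/E$ groups. For each group, the
polynomials of degree less than $E$ map onto $\bigoplus\C[z]/(\Phi_N)$, by the
Chinese remainder theorem. So the sum of $\varphi(N)-\beta_N$ over the group is at
most $E-\beta\le E/12$. Hence
\[
\sum_{N\in\cN}\varphi(N)\bigl(\varphi(N)-\beta_N\bigr)
\le P\cdot\frac{3\nu}E\cdot\frac E{12}=\frac{P\nu}4\le\frac\sigma2.\qedhere
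\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:rank}]
Suppose that $\dim\cA-\dim\cA_J<2\sigma n$. Since $\nu\le300E$ and $P\le\delta^2$, we
have $\delta\nu L\le0.003XEL$ and $2\sigma n\le600\delta^2En\le0.001XEL$. Therefore
\begin{equation}\label{Eq:big}
\dim\cA_J\ge u-\delta\nu L-2\sigma n\ge0.98XEL.
\end{equation}

We first choose an element of $\cA_J$ that satisfies nearly as many further
conditions as this dimension allows. Let $K=(XE)^2\lambda$ and
$\kappa=\lfloor(\dim\cA_J-1)/K\rfloor$, so that $K=O(1)$ and $XE\kappa\le n$. Take
disjoint sets $S_1,\dots,S_K$, each consisting of $\kappa$ consecutive integers
greater than $R$. For an $X$-tuple $T$ of polynomials of degree less than $E$, put
\[
\ell_\xi(T)=\sum_{D=1}^X\xi^{E(D-1)}T_D(\xi).
\]
Since $K\kappa<\dim\cA_J$, there is a nonzero $A\in\cA_J$ such that
$\ell_\xi(A(x))=0$ for all $\xi=1,\dots,K$ and all $x\in S_\xi$.

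We now find three families of zeros of the Casorati determinant $W$ of this $A$. We
use the following fact. If $r$ independent constant linear forms on $\cV\oplus\cB$,
applied to each of $v_0,\dots,v_{w-1}$, give functions that vanish to order $j$ at a
positive point, then $W$ vanishes there to order at least $rj$. To see this, take
the forms as the first $r$ coordinates.

First, for real $t$ let $r(t)$ be the rank of the map that sends $T\in\cV$ to its
entries $T_D$ with $Dt\in\Z$. This function has period $1$, and it is zero unless $t$
is rational with denominator at most $X$. Since $\Pi_D^k$ divides $A_D$, the
determinant $W$ vanishes to order at least $kr(t)$ at each $t\in(0,R-w]$. This gives
at least $Z-O(1)$ zeros, where
\[
Z=k\sum_{0<t\le R}r(t).
\]

Second, let $x$ and $x+w$ lie in $J$ and have denominator $N$. For each root $\omega$
of $\Phi_N$, consider the linear form
\[
(T,B)\longmapsto\sum_DT_D(\omega)H_D(x)+B(\omega).
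\]
By \eqref{Eq:shift}, its value on $v_i(x)$ is $G_A(x+i,\omega)$, which is zero for
$i<w$ because $A\in\cA_J$. The restrictions of these forms to $\cB$ already have
rank $\beta_N$. This gives at least $6n\sum_N\varphi(N)\beta_N-O(1)$ zeros. They are
different from those of the first family, since $N>X$.

Third, for nonzero $T$ the expression $\ell_\xi(T)$ is a nonzero polynomial in $\xi$
of degree less than $XE$. So at least $K-XE$ of the forms $\ell_1,\dots,\ell_K$ are
nonzero on $\cV$. For each of these, $W(x)=0$ whenever $x$ and $x+w$ lie in $S_\xi$.
This gives at least
\[
(K-XE)(\kappa-w)\ge\dim\cA_J-n-O(1)
\]
zeros, all greater than $R$ and hence not yet counted.

By Lemma \ref{Lem:W}, we conclude that
\begin{equation}\label{Eq:count}
Z+6n\sum_{N\in\cN}\varphi(N)\beta_N+\dim\cA_J\le(\rho+\beta)L+n+O(1).
\end{equation}
We use this inequality twice. Dropping the first two terms and applying
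\eqref{Eq:big}, we get $0.98XEL\le(X+1)\beta L+n+O(1)$. Hence $\beta\ge11E/12$ for
large $n$, and by Lemma \ref{Lem:beta} the second term of \eqref{Eq:count} is at
least $3\sigma n$.

Next, every tuple in $\cV$ satisfies the congruences \eqref{Eq:adm}. So a polynomial
in $x$ of degree less than $L$ with coefficients in $\cV$ lies in $\cA$ as soon as
its $D$th entry is divisible by $\Pi_D^k$ for every $D$. This amounts to $kr(t)$
linear conditions at each $t\in(0,R]$, and therefore $\dim\cA\ge\rho L-Z$. Now
\eqref{Eq:count} yields
\[
\dim\cA-\dim\cA_J\ge3\sigma n-\beta L-n-O(1).
\]
By \eqref{Eq:assume}, $\beta L\le E\lambda n\le P\nu n/250\le\sigma n/125$. So the
right side exceeds $2\sigma n$ for large $n$, contrary to our supposition.
\end{proof}

\end{document}
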